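\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Level sets and QC maps in space]{Level sets and boundary values\\ of quasiconformal maps in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove counterparts of the Hayman--Wu and Bishop--Jones theorems for quasiconformal maps in $\R^n$, $n\geq 3$. Let $\Gamma$ be a uniformly rectifiable set of dimension $n-1$, and let $g$ map a domain quasiconformally onto the unit ball. First, we show that the $(n-1)$st power of the averaged derivative of $g$ has a uniformly bounded integral over $\Gamma$, and that it induces a Carleson measure on the ball. Second, we show that subsets of $\Gamma$ of small area correspond to subsets of the unit sphere of small area. No condition is imposed on the boundary of the domain. The proofs rest on an estimate for the logarithmic derivative along radial curves, applied to a boundary measure constructed from the map.
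\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a conformal map of a domain $D\subset\mathbb{C}$ onto the unit disk. By a theorem of Hayman and Wu \cite{HW}, there is an absolute constant $C$ such that
\begin{equation}\label{eq:HW}
\int_{\Gamma\cap D}|g'|\,d\cH^1\leq C
\end{equation}
for every line $\Gamma$. Other proofs and extensions were given in \cite{GGJ,FHM}. Bishop and Jones \cite{BJ} then showed that the curves $\Gamma$ for which \eqref{eq:HW} holds, with $C=C(\Gamma)$, are precisely the Ahlfors regular ones. They also proved that a set of zero length on a rectifiable curve has zero harmonic measure in every simply connected domain. For lines this is due to {\O}ksendal \cite{O}.

In higher dimensions the statement about harmonic measure fails for topological balls \cite{Wu}, although it can be recovered when the boundary is thick \cite{AAM}. A different way of passing to $\R^n$ is to keep the map and let it be quasiconformal. Heinonen \cite{H1,H2,H3} developed the boundary theory in this direction, guided by the principle that for $n\geq3$ such maps behave much like conformal maps in the plane. We address the question whether the theorems of Hayman--Wu and Bishop--Jones obey this principle, and we answer it affirmatively.

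Let $B$ be the unit ball in $\R^n$. A quasiconformal map $g:D\to B$ may send a piece of a hyperplane to a set of infinite area, so the derivative in \eqref{eq:HW} has to be averaged. We put
\[
\tau_g(y):=\frac{1-|g(y)|}{\dist(y,\partial D)},\qquad y\in D.
\]
This quantity is comparable to $|g'|$ for planar conformal maps, and to the averaged derivative of Astala and Gehring \cite{AG} in general. The role of regular curves is taken by the uniformly rectifiable sets of David and Semmes \cite{DS}. These include hyperplanes, spheres, Lipschitz graphs and bi-Lipschitz images of $\R^{n-1}$.

\begin{thm}\label{t:HW}
Let $n\geq3$, let $\Gamma\subset\R^n$ be uniformly rectifiable of dimension $n-1$, and let $g$ be a $K$-quasiconformal map of a domain $D\subset\R^n$ onto $B$. Then
\begin{equation}\label{eq:main}
\int_{\Gamma\cap g^{-1}(B\cap B(\omega,t))}\tau_g^{\,n-1}\,d\cH^{n-1}\leq Ct^{n-1}\quad\text{for all }\omega\in\partial B,\ t>0.
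\end{equation}
In particular, $\int_{\Gamma\cap D}\tau_g^{\,n-1}\,d\cH^{n-1}\leq 2^{n-1}C$. The constant $C$ depends only on $n$, $K$ and the uniform rectifiability constants of $\Gamma$.
\end{thm}

We know of no earlier version of Theorem \ref{t:HW}, even for a hyperplane. Recent work on averaged derivatives, such as \cite{AC,KLP}, concerns Hardy and Bergman spaces rather than level sets. Our second result is about the radial limit $f^*$ of the inverse map. We write $\sigma$ for normalized surface measure on $\partial B$.

\begin{thm}\label{t:BJ}
Let $n$ and $\Gamma$ be as above. For every $K\geq1$ and $\kappa>0$ there is $\eta>0$, depending only on $n$, $K$, $\kappa$ and the constants of $\Gamma$, such that the following holds. If $f:B\to D\subset\R^n$ is a $K$-quasiconformal homeomorphism and $E\subset\Gamma$ is a Borel set, then
\[
\cH^{n-1}(E)\leq\eta\,\dist(f(0),\partial D)^{n-1}\quad\Longrightarrow\quad\sigma(\{\omega:\,f^*(\omega)\in E\})\leq\kappa .
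\]
In particular, the image of $\sigma$ under $f^*$ is absolutely continuous with respect to $\cH^{n-1}$ on $\Gamma$.
\end{thm}

Theorem \ref{t:BJ} is false for $n=2$, already for self-maps of the disk \cite{BA}. Some hypothesis on $\Gamma$ is also needed, since Ntalampekos and Romney \cite{NR} constructed quasiconformal maps of $\R^3$ that send a planar set of positive area to a set of zero area. The closest earlier results are those of Heinonen \cite{H1,H2,H3}, obtained under conditions such as the existence of cones or tangents at the boundary points in question, and the theorem of Semmes \cite{S} that quasisymmetric maps between subsets of $\R^m$, $m\geq2$, preserve null sets. We claim no priority for qualitative special cases of Theorem \ref{t:BJ} that those papers may cover. Here $D$ is an arbitrary quasiconformal image of the ball, so its boundary map need not be continuous, injective or quasisymmetric.

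Our starting point is the method by which Adamowicz and F\"assler \cite[Section 5.2]{AF} compare the value of a quasiconformal map at a point with its values over the shadow of that point. Building on Jones \cite{J}, Zinsmeister \cite{Z}, and Astala and Koskela \cite{AK}, they observe that a large change of the map along a radial curve forces a large integral of its logarithmic derivative, and that a volume bound makes such curves rare. We use this argument for three boundary measures: surface measure, length on a line, and a measure $\nu$ built from the map (Section \ref{s:mod}). For a close relative of the resulting estimate, see Bonk, Koskela and Rohde \cite{BKR}.

The measure $\nu$ is designed so that every cross-section of large $\nu$-measure has an image of large area. This bounds the number of times that a $\nu$-typical radius meets $g(\Gamma\cap D)$. To pass from $\nu$ to $\sigma$, we sort the scales according to the flatness of $\Gamma$, in the spirit of \cite{BJ,DS}. On flat stretches we use a length--area argument of the kind found in \cite{G,V,S}. This last step is where $n\geq3$ matters.

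Taking $D$ to be a ball shows that the bound $\cH^{n-1}(\Gamma\cap B(y,t))\lesssim t^{n-1}$ is necessary in Theorem \ref{t:HW}. We do not determine whether Ahlfors regularity alone is sufficient.

\medskip
\textbf{Structure of the paper.} Section \ref{s:prelim} collects the background results. In Section \ref{s:mod} we prove the estimate for shadows and construct $\nu$. Section \ref{s:Carl} contains the central result, Theorem \ref{t:transfer}, which transfers Carleson conditions from the image to the source. Theorems \ref{t:HW} and \ref{t:BJ} are deduced in Section \ref{s:appl}. One geometric lemma is postponed to Appendix \ref{s:app}.

\textbf{Notation.} Throughout, $m:=n-1\geq2$, and $|E|$ is the Lebesgue measure of $E\subset\R^m$. We write $a\lesssim b$ if $a\leq Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Constants may depend on $n$, $K$ and the constants of $\Gamma$. Further dependence is indicated by a subscript or explained in the text.

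\section{Preliminaries}\label{s:prelim}

\subsection{Uniformly rectifiable sets}
A closed set $\Gamma\subset\R^n$ is \emph{$m$-regular} if $\cH^m(\Gamma\cap B(z,t))\sim t^m$ for $z\in\Gamma$ and $0<t<\diam\Gamma$. Let
\[
b\beta(z,t):=\frac1t\inf_P\Big(\sup_{y\in\Gamma\cap B(z,t)}\dist(y,P)+\sup_{y\in P\cap B(z,t)}\dist(y,\Gamma)\Big),
\]
where $P$ ranges over all hyperplanes. By \cite[Theorem I.2.4]{DS}, an $m$-regular set is \emph{uniformly rectifiable} if and only if, for every $\ep>0$,
\begin{equation}\label{eq:BWGL}
\int_0^s\cH^m(\{z\in\Gamma\cap B(z_0,s):\,b\beta(z,t)>\ep\})\,\frac{dt}{t}\leq C(\ep)s^m
\end{equation}
whenever $z_0\in\Gamma$ and $0<s<\diam\Gamma$. This is the only characterization we use.

If $\Gamma$ is bounded, its union with a hyperplane at distance $\diam\Gamma$ from it is again uniformly rectifiable, with controlled constants. Since our statements only become stronger when $\Gamma$ is enlarged, we assume from now on that $\Gamma$ is unbounded.

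\subsection{Quasiconformal mappings}
Until the end of Section \ref{s:Carl}, and in the Appendix, $f$ is a $K$-quasiconformal map of $\U:=\R^m\times(0,\infty)$ onto a domain $D\subset\R^n$. Then $D\neq\R^n$, and we set $\delta(y):=\dist(y,\partial D)$.

\subsubsection{The quasihyperbolic metric}
The quasihyperbolic metric $k_G$ of a domain $G$ is the geodesic metric with length element $|dy|/\dist(y,\partial G)$. Thus $k:=k_{\U}$ is the hyperbolic metric. We have
\[
\log\Big(1+\frac{|y-y'|}{\delta(y)}\Big)\leq k_D(y,y'),\qquad k_D(y,y')\leq\frac{2|y-y'|}{\delta(y)}\ \text{ if }|y-y'|\leq\frac{\delta(y)}2 .
\]
Gehring and Osgood \cite{GO} proved that, for some $a=a(n,K)\in(0,1]$,
\begin{equation}\label{eq:GO}
k_D(f(x),f(x'))\lesssim\max\{k(x,x'),k(x,x')^a\}.
\end{equation}
The same holds for $f^{-1}$.

\subsubsection{Whitney boxes}
By a \emph{cube} we mean a half-open dyadic cube $Q\subset\R^m$, with side length $\ell_Q$ and center $c_Q$. Put
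\[
W_Q:=\overline Q\times[\ell_Q/2,\ell_Q],\quad x_Q:=(c_Q,\ell_Q),\quad y_Q:=f(x_Q),\quad r_Q:=\delta(y_Q).
\]
Note that $r_R\leq r_Q+|y_R-y_Q|$ for all cubes $Q,R$. The inequalities above have the following consequences.
\begin{enumerate}
\item[(W1)] If $k(x,x_Q)\leq L$, then $\delta(f(x))\sim_Lr_Q$ and $|f(x)-y_Q|\lesssim_Lr_Q$.
\item[(W2)] The balls $B_Q:=B(y_Q,r_Q/2)$ have bounded overlap. Indeed, $y\in B_Q$ implies $k(f^{-1}(y),x_Q)\lesssim1$.
\item[(W3)] Given $y\in\R^n$, $t>0$ and $L\geq1$, at most $C(L)$ cubes satisfy $t/L\leq r_Q\leq Lt$ and $|y_Q-y|\leq Lt$. This follows from (W2) by comparing volumes.
\end{enumerate}

\subsection{Hyperbolic geometry}
Let $\varrho$ be the hyperbolic metric of $\R^n\times(0,\infty)$, and define
\[
p(x):=(f(x),\delta(f(x))),\qquad p_Q:=p(x_Q)=(y_Q,r_Q).
\]
Since $\delta$ is $1$-Lipschitz, \eqref{eq:GO} gives
\begin{equation}\label{eq:plip}
\varrho(p(x),p(x'))\lesssim1+k(x,x').
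\end{equation}
In a real hyperbolic space, each side of a geodesic triangle or quadrilateral lies within distance $2$ of the union of the other sides. In a half-space $H$ one has \cite[Chapter 2]{Vu}
\begin{equation}\label{eq:j}
j_H\leq k_H\leq2j_H,\qquad j_H(y,y'):=\log\Big(1+\frac{|y-y'|}{\min\{\dist(y,\partial H),\dist(y',\partial H)\}}\Big).
\end{equation}
We also need the stability of local quasigeodesics.

\begin{thm}[{\cite[Chapter 5]{GH}}]\label{t:local}
For every $\lambda\geq1$ there are $A_0,\lambda'\geq1$ with the following property. Suppose that $\varphi$ maps a compact interval into $(\R^n\times(0,\infty),\varrho)$, and that
\[
\lambda^{-1}|s-t|-\lambda\leq\varrho(\varphi(s),\varphi(t))\leq\lambda|s-t|+\lambda\quad\text{whenever }|s-t|\leq A_0 .
\]
Then these inequalities hold for all $s,t$ with $\lambda'$ in place of $\lambda$. Moreover, the image of $\varphi$ is within Hausdorff distance $\lambda'$ of the geodesic with the same endpoints.
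\end{thm}

\section{Consequences of modulus estimates}\label{s:mod}

The goal of this section is the following proposition. It does not involve $\Gamma$.

\begin{proposition}\label{p:nu}
There is $\alpha=\alpha(n,K)>0$ such that, for every cube $Q_1$ and every dyadic $h<\ell_{Q_1}$, there is a probability measure $\nu$ on $Q_1$ with the following properties.
\begin{enumerate}
\item If $R\subset Q\subset Q_1$ are cubes, then $0<\nu(R)\leq(\ell_R/\ell_Q)^\alpha\nu(Q)$.
\item If $\cA$ is a family of disjoint subcubes of a cube $Q\subset Q_1$, all of side length at least $h$, then
\begin{equation}\label{eq:holder}
\frac{\nu(\bigcup\cA)}{\nu(Q)}\lesssim\Big(\sum_{R\in\cA}\frac{r_R^m}{r_Q^m}\Big)^{\frac1m}\Big(\frac{|\bigcup\cA|}{|Q|}\Big)^{1-\frac1m}.
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Points and shadows}
We regard $Q$ as the shadow of $x_Q$. For $M\geq2$, let $F_M(Q)$ be the union of the cubes $R\subset Q$ with $|y_R-y_Q|>Mr_Q$. By (W1), if $\xi\in Q\setminus F_M(Q)$, then $f$ maps the segment $\{\xi\}\times(0,\ell_Q]$ into $B(y_Q,CMr_Q)$.

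\begin{lemma}\label{l:shadow}
Let $\alpha>0$, and let $\mu$ be a probability measure on $Q$ such that $\mu(R)\leq(\ell_R/\ell_Q)^\alpha$ for all cubes $R\subset Q$. Then
\[
\mu(F_M(Q))\lesssim_\alpha(\log M)^{-m/n}\quad\text{for all }M\geq2 .
\]
\end{lemma}

\begin{proof}
We may assume that $y_Q=0$ and $r_Q=1$, so that $r_R\leq1+|y_R|$. For $R\subset Q$, set $a_R:=r_R/(1+|y_R|)$ if $|y_R|\leq M$, and $a_R:=0$ otherwise. If $R'$ is a child of $R$, then (W1) gives
\[
\log(1+|y_{R'}|)-\log(1+|y_R|)\lesssim\frac{r_R}{1+|y_R|}.
\]
Let $\xi\in F_M(Q)$. Summing over the cubes that contain $\xi$, until $|y_R|$ first exceeds $M$, we obtain $\sum_{R\ni\xi}a_R\gtrsim\log M$. On the other hand, $1+|y|\leq2(1+|y_R|)$ on $B_R$, so (W2) yields
\[
\sum_{R\subset Q}a_R^n\lesssim\int_{B(0,2M+1)}\frac{dy}{(1+|y|)^n}\lesssim\log M .
\]
Finally, $\sum_{R\subset Q}\mu(R)^{n/m}\leq\sum_{j\geq0}2^{-j\alpha/m}\lesssim_\alpha1$. By H\"older's inequality,
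\[
\mu(F_M(Q))\log M\lesssim\sum_{R\subset Q}a_R\,\mu(R)\lesssim_\alpha(\log M)^{1/n}.\qedhere
\]
\end{proof}

\subsection{Construction of the boundary measure}
We first record a standard modulus estimate.

\begin{lemma}\label{l:cross}
If $\gamma\subset\overline{3Q}\times(0,\ell_Q]$ is a continuum with $\diam\gamma\geq\ell_Q$, then $\diam f(\gamma)\gtrsim r_Q$.
\end{lemma}

\begin{proof}
Put $t:=\diam f(\gamma)$ and assume that $t<r_Q/4$. If $f(\gamma)$ meets $B_Q$, then its $k_D$-diameter is $\lesssim t/r_Q$. As the $k$-diameter of $\gamma$ is $\gtrsim1$, the claim follows from \eqref{eq:GO} for $f^{-1}$.

Otherwise, let $F$ be a closed hyperbolic ball about $x_Q$, of radius $c(n,K)$, with $f(F)\subset B(y_Q,r_Q/4)$. The continua $F$ and $\gamma$ are disjoint, and their distance is at most a constant multiple of the smaller diameter. Hence the curves joining them in $\U$ have $n$-modulus $\gtrsim1$, see \cite[Chapters 5 and 7]{Vu}. The image curves cross a spherical ring with radii $t$ and $r_Q/4$. Thus $1\lesssim(\log(r_Q/4t))^{1-n}$, which gives $t\gtrsim r_Q$.
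\end{proof}

\begin{lemma}\label{l:cut}
Let $w_Q:=r_Q\ell_Q^{m-1}$. If $\cA$ is a finite partition of $Q$ into cubes, then $w_Q\lesssim\sum_{R\in\cA}w_R$.
\end{lemma}

\begin{proof}
Fix a line $L\subset\R^m$ that is parallel to $e_1$ and meets $Q$. If $R\in\cA$ meets $L$, put $R^\pm:=R\pm\ell_Re_1$. We apply Lemma \ref{l:shadow} to normalized length on $L\cap R^\pm$, with $\alpha=1$ and a large $M=M(n,K)$. It provides points
\[
a_R\in L\cap R^-\setminus F_M(R^-),\qquad b_R\in L\cap R^+\setminus F_M(R^+)
\]
such that $L\cap\overline R\subset(a_R,b_R)$. By (W1), the arch
\[
\gamma_R:=\big(\{a_R,b_R\}\times(0,\ell_R]\big)\cup\big([a_R,b_R]\times\{\ell_R\}\big)
\]
satisfies $\diam f(\gamma_R)\lesssim r_R$.

Choose a minimal subfamily of the intervals $(a_R,b_R)$ that covers $L\cap\overline Q$, and order it from left to right. Consecutive intervals overlap without being nested, so the top of the lower arch meets a leg of the other one. The union of the selected arches therefore contains a continuum as in Lemma \ref{l:cross}. We conclude that
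\[
r_Q\lesssim\sum_{R\in\cA,\ R\cap L\neq\emptyset}r_R .
\]
Integration over all such lines $L$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nu}]
Let $v_Q$ be the infimum of $\sum_{R\in\cA}w_R$ over all finite partitions $\cA$ of $Q$ into cubes. By Lemma \ref{l:cut}, $v_Q\sim w_Q$. By definition, $v_Q\leq\sum_{Q''}v_{Q''}$, where $Q''$ runs over the children of $Q$.

Set $\nu(Q_1):=1$. If $\ell_Q>h$ and $Q'$ is a child of $Q$, set
\[
\nu(Q'):=\nu(Q)\,\frac{v_{Q'}}{\sum_{Q''}v_{Q''}}.
\]
On cubes of side length $h$, let $\nu$ be a multiple of Lebesgue measure. By (W1), the numbers $v_{Q''}$ are comparable to each other. Hence each child receives at most a fixed fraction $2^{-\alpha}<1$ of the mass of its parent, which proves (1).

Since $\nu(Q')/\nu(Q)\leq v_{Q'}/v_Q$, multiplication along a chain of cubes gives
\[
\frac{\nu(R)}{\nu(Q)}\leq\frac{v_R}{v_Q}\lesssim\frac{r_R}{r_Q}\Big(\frac{|R|}{|Q|}\Big)^{1-\frac1m}\qquad\text{for }R\subset Q,\ \ell_R\geq h .
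\]
Now (2) follows from H\"older's inequality.
\end{proof}

\section{Carleson families}\label{s:Carl}

In this section we show that a Carleson condition in the image, for boxes that lie near $\Gamma$, implies a Carleson condition in the source.

\begin{definition}
A family $\cG$ of cubes is \emph{$C_0$-packed} if
\[
\sum_{Q\in\cG,\ |y_Q-y|\leq t,\ r_Q\leq t}r_Q^m\leq C_0t^m\quad\text{for all }y\in\R^n,\ t>0 .
\]
\end{definition}

\begin{thm}\label{t:transfer}
Let $\cG$ be $C_0$-packed, and assume that $\dist(y_Q,\Gamma)\leq C_0r_Q$ for all $Q\in\cG$. Then
\[
\sum_{Q\in\cG,\ Q\subset Q_0}|Q|\lesssim_{C_0}|Q_0|\quad\text{for every cube }Q_0 .
\]
\end{thm}

The basic example is the following.

\begin{lemma}\label{l:F}
The family $\cF:=\{Q:\,f(W_Q)\cap\Gamma\neq\emptyset\}$ satisfies the assumptions of Theorem \ref{t:transfer} with $C_0\lesssim1$.
\end{lemma}

\begin{proof}
For $Q\in\cF$, choose $u_Q\in f(W_Q)\cap\Gamma$. By (W1), $|u_Q-y_Q|\lesssim r_Q\sim\delta(u_Q)$. The sets $\Gamma\cap B(u_Q,\delta(u_Q)/2)$ have $\cH^m$-measure $\sim r_Q^m$, and they have bounded overlap for the same reason as in (W2). The packing condition now follows from the regularity of $\Gamma$.
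\end{proof}

Increasing $C_0$ if necessary, we assume in the proof of Theorem \ref{t:transfer} that $\cF\subset\cG$. For the rest of this section and in the Appendix, constants may also depend on $C_0$.

\subsection{Three types of cubes}
By Lemma \ref{l:shadow}, there is $M_0$ such that $|F_{M_0}(Q)|\leq|Q|/2$ for all $Q$. Put $M_1:=M_0+C_0(M_0+1)$. We call $Q$ \emph{near} if $\dist(y_Q,\Gamma)\leq M_1r_Q$, and \emph{far} otherwise. Then
\begin{equation}\label{eq:far}
\text{if $Q$ is far, every $R\in\cG$ with $R\subset Q$ lies in $F_{M_0}(Q)$.}
\end{equation}
Indeed, otherwise $|y_R-y_Q|\leq M_0r_Q$ and $r_R\leq(M_0+1)r_Q$, so that $Q$ would be near.

Let $z_Q$ be a point of $\Gamma$ closest to $y_Q$. We use a large integer $J$ and a small $\ep>0$, to be fixed in Proposition \ref{p:tree}. The \emph{neighbors} of $Q$ are the members of
\[
\cN(Q):=\{Q':\,2^{-J}\leq\ell_{Q'}/\ell_Q\leq2^J,\ \dist(Q,Q')\leq2^J\ell_Q\}.
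\]
If $Q'$ is a neighbor of $Q$, then the parent of $Q'$ is a neighbor of the parent of $Q$.

\begin{definition}
A cube $Q$ is an \emph{exit cube} if it has a far neighbor. Any other cube is \emph{good} if
\[
\cN(Q)\cap\cG=\emptyset\quad\text{and}\quad b\beta(z_Q,r_Q/\ep)\leq\ep^2,
\]
and \emph{bad} if one of these two conditions fails.
\end{definition}

\begin{lemma}\label{l:bad}
The family of bad cubes is $C(J,\ep)$-packed.
\end{lemma}

\begin{proof}
If $Q'\in\cN(Q)\cap\cG$, then $r_{Q'}\sim_Jr_Q$ and $|y_{Q'}-y_Q|\lesssim_Jr_Q$ by (W1). Each $Q'$ is a neighbor of at most $C(J)$ cubes. Hence the cubes with a neighbor in $\cG$ form a packed family.

Next, let $Q$ be a bad cube with $b\beta(z_Q,r_Q/\ep)>\ep^2$. Then $b\beta>\ep^2/4$ on the set
\[
(\Gamma\cap B(z_Q,r_Q))\times[2r_Q/\ep,4r_Q/\ep],
\]
whose measure with respect to $d\cH^m\,dt/t$ is $\sim r_Q^m$. Bad cubes are near, so these sets have bounded overlap by (W3). It remains to apply \eqref{eq:BWGL}.
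\end{proof}

The main geometric input is an area bound for stretches of good cubes.

\begin{proposition}\label{p:tree}
The parameters $J$ and $\ep$ can be chosen, depending only on $n$, $K$, $C_0$ and the constants of $\Gamma$, so that the following holds. Let $\cA$ be a finite family of disjoint proper subcubes of a cube $T$. Assume that $Q$ is good whenever $R\subsetneq Q\subsetneq T$ for some $R\in\cA$. Then
\[
\sum_{R\in\cA,\ |y_R-y_T|\leq Mr_T}r_R^m\lesssim_Mr_T^m\quad\text{for all }M\geq2 .
\]
\end{proposition}

We postpone the proof to Section \ref{ss:tree}.

\subsection{Proof of Theorem \ref{t:transfer} using Proposition \ref{p:tree}}
Fix a dyadic number $h>0$. For a cube $Q_0$ and $\xi\in Q_0$, let $N_{Q_0}(\xi)$ be the number of cubes $Q\in\cG$ with $\xi\in Q\subset Q_0$ and $\ell_Q\geq h$. We will find $N'$ and $c>0$, independent of $h$ and $Q_0$, such that
\begin{equation}\label{eq:goal}
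|\{\xi\in Q_0:\,N_{Q_0}(\xi)\leq N'\}|\geq c|Q_0| .
\end{equation}
This suffices by the usual John--Nirenberg argument. Indeed, $\{N_{Q_0}>N'\}$ is a disjoint union of cubes $R$ on which $N_{Q_0}=N'+N_R$. Let $S<\infty$ be the supremum of $|Q|^{-1}\int_QN_Q$ over the subcubes $Q$ of a fixed cube. Then \eqref{eq:goal} gives $S\leq N'+(1-c)S$, that is, $S\leq N'/c$. Letting $h\to0$ proves the theorem.

Let $Q_1$ be the cube of side length $2^{-J-3}\ell_{Q_0}$ that contains $c_{Q_0}$. All neighbors of subcubes of $Q_1$ are contained in $Q_0$. We may assume that $\ell_{Q_1}>h$, since otherwise $N_{Q_0}\leq J+4$. Let $\nu$ be the measure from Proposition \ref{p:nu}.

For $T\subset Q_1$ with $\ell_T>h$, let $\cS(T)$ consist of the maximal cubes $R\subsetneq T$ that either fail to be good or have side length $h$. These cubes partition $T$. We call $R\in\cS(T)$ \emph{terminal} if it is an exit cube or $\ell_R=h$. The other members of $\cS(T)$ are bad. Put $\cS_0(T):=\{T\}$, and let $\cS_{j+1}(T)$ consist of the nonterminal members of the families $\cS(R)$, $R\in\cS_j(T)$. Then
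\[
Z_j(T):=T\setminus\bigcup\cS_j(T)
\]
is the union of the terminal cubes produced in the first $j$ steps.

\medskip
\emph{Step 1. There is $N\lesssim1$ such that $\nu(Z_N(Q_1))\geq1/2$.}

By Lemma \ref{l:shadow}, we can fix $M\lesssim1$ with $\nu(F_M(Q_1))\leq1/4$. Suppose that $\nu(Z_N(Q_1))<1/2$. Then, for each $j=1,\dots,N$, the cubes $R\in\cS_j(Q_1)$ with $|y_R-y_{Q_1}|\leq Mr_{Q_1}$ have total $\nu$-measure at least $1/4$. By \eqref{eq:holder}, they satisfy
\[
\sum r_R^m\gtrsim r_{Q_1}^m .
\]
These cubes are bad, they have $r_R\leq(M+1)r_{Q_1}$, and different $j$ give different cubes. Summing over $j$ and using Lemma \ref{l:bad}, we get $N\lesssim1$. Any larger $N$ therefore has the desired property.

\medskip
\emph{Step 2. For this $N$ we have $|Z_N(Q_1)|\gtrsim|Q_1|$.}

Let $\cA\subset\cS(T)$. The cubes $R\in\cA$ with $|y_R-y_T|>Mr_T$ lie in $F_M(T)$, which we estimate by Lemma \ref{l:shadow}. To the remaining cubes we apply \eqref{eq:holder} and Proposition \ref{p:tree}. This gives
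\[
\frac{\nu(\bigcup\cA)}{\nu(T)}\leq C(\log M)^{-m/n}+C(M)\Big(\frac{|\bigcup\cA|}{|T|}\Big)^{1-\frac1m}\quad\text{for all }M\geq2 .
\]
Since $m\geq2$, for every $\kappa>0$ there is $\eta(\kappa)\in(0,1)$ such that
\begin{equation}\label{eq:ac}
\Big|\bigcup\cA\Big|\leq\eta(\kappa)|T|\quad\Longrightarrow\quad\nu\Big(\bigcup\cA\Big)\leq\kappa\,\nu(T).
\end{equation}
Set $\eta_0(\kappa):=1/2$ and $\eta_{j+1}(\kappa):=\eta(\kappa/2)\,\eta_j(\kappa/2)$. We claim that, for all $T$ and $\kappa$,
\begin{equation}\label{eq:ind}
|Z_j(T)|\leq\eta_j(\kappa)|T|\quad\Longrightarrow\quad\nu(Z_j(T))\leq\kappa\,\nu(T).
\end{equation}
This is trivial for $j=0$. Assume it for $j$, and suppose that $|Z_{j+1}(T)|\leq\eta_{j+1}(\kappa)|T|$. Let $\cA$ consist of those $R\in\cS(T)$ in which $Z_{j+1}(T)$ has Lebesgue density greater than $\eta_j(\kappa/2)$. Then $|\bigcup\cA|\leq\eta(\kappa/2)|T|$, so $\nu(\bigcup\cA)\leq\kappa\,\nu(T)/2$ by \eqref{eq:ac}.

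Every other $R\in\cS(T)$ is nonterminal, and $Z_{j+1}(T)\cap R=Z_j(R)$. By the induction hypothesis, this set has $\nu$-measure at most $\kappa\,\nu(R)/2$. Summation proves \eqref{eq:ind} for $j+1$. Together with Step 1, we obtain $|Z_N(Q_1)|>\eta_N(1/4)|Q_1|$.

\medskip
\emph{Step 3. Proof of \eqref{eq:goal}.}

Put $N':=N+2J+4$ and $G:=\{\xi\in Q_0:\,N_{Q_0}(\xi)\leq N'\}$. Let $R$ be one of the terminal cubes that make up $Z_N(Q_1)$. Among the cubes containing $R$ with side length at most $2^J\ell_{Q_0}$, at most $N'$ fail to be good. Namely, at most $N$ of these lie strictly inside $Q_1$, and at most $2J+4$ contain $Q_1$.

Let $R'\in\cN(R)$. If the $i$th ancestor of $R'$ belongs to $\cG$, where $i\geq0$, then the $i$th ancestor of $R$ is not good. Hence at most $N'$ cubes $Q\in\cG$ satisfy $R'\subset Q\subset Q_0$.

If $\ell_R=h$, we take $R'=R$ and conclude that $R\subset G$. Otherwise we take $R'$ to be far. Then \eqref{eq:far} shows that $R'\setminus F_{M_0}(R')\subset G$, and this set has measure at least $|R'|/2$. In both cases, the Hardy--Littlewood maximal function of $\chi_G$ is at least $c(J)$ on $R$. The weak type $(1,1)$ inequality and Step 2 give
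\[
|G|\gtrsim|Z_N(Q_1)|\gtrsim|Q_0| .
\]
This proves \eqref{eq:goal} and the theorem. \qed

\subsection{Proof of Proposition \ref{p:tree}}\label{ss:tree}
Near a good cube, $D$ resembles a half-space. The next lemma expresses this in the form that we need, and it is proved in the Appendix.

\begin{lemma}\label{l:good}
There is $\lambda\lesssim1$ with the following property. Given $A\geq1$, for all sufficiently large $J$ and all sufficiently small $\ep$, every good cube $Q$ satisfies
\[
k(x,x')\leq\lambda\big(1+\varrho(p(x),p(x'))\big)\quad\text{whenever }k(x,x_Q)\leq A,\ k(x',x_Q)\leq A .
\]
The constant $\lambda$ does not depend on $A$, $J$ or $\ep$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:tree}]
By treating the children of $T$ separately and using (W1), we may assume that $T$ itself is good. Enlarge $\lambda$ so that it also serves as the constant in \eqref{eq:plip}, and let $A_0,\lambda'$ be given by Theorem \ref{t:local}.

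Let $J_0$ be an integer to be chosen below. For $R\in\cA$, let $R^*$ be the cube of side length $2^{-J_0}\ell_R$ that contains $c_R$. Put
\[
Y:=\{x_Q:\,R^*\subset Q\subset T\text{ for some }R\in\cA\}.
\]
The geodesic from $x_T$ to $x_Q$ stays within bounded distance of the points $x_{Q'}$ with $Q\subset Q'\subset T$. Since triangles are thin, a geodesic between two points of $Y$ therefore stays within distance $C(J_0+1)$ of the points $x_{Q'}$ with $Q'$ good.

We choose $J>J_0$ and $\ep$ by Lemma \ref{l:good}, with $A:=A_0+C(J_0+1)$. Then Theorem \ref{t:local} applies to the restriction of $p$ to any such geodesic. This has two consequences, with constants independent of $J_0$:
\begin{enumerate}
\item[(a)] $k(x,x')\lesssim1+\varrho(p(x),p(x'))$ for all $x,x'\in Y$;
\item[(b)] every point of the geodesic from $p_T$ to $p_{R^*}$ is within bounded distance of some $p_Q$ with $R^*\subset Q\subset T$.
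\end{enumerate}

From now on we consider only the cubes $R\in\cA$ with $|y_R-y_T|\leq Mr_T$. The cube $R^*$ is near, because it is a neighbor of the good parent of $R$. Define
\[
P_R:=\Gamma\cap B(z_{R^*},r_{R^*}).
\]
By (W1) and regularity,
\begin{equation}\label{eq:PR}
\cH^m(P_R)\sim_{J_0}r_R^m\quad\text{and}\quad P_R\subset B(y_T,C(J_0,M)r_T).
\end{equation}
Let $\theta=\theta(J_0,M)>0$ be small. By (W3), the cubes with $r_{R^*}>\theta r_T$ contribute $\lesssim_{J_0,M}r_T^m$ to our sum. We show that the sets $P_R$ of the remaining cubes are pairwise disjoint. In view of \eqref{eq:PR}, this will complete the proof.

Suppose that $z\in P_R\cap P_S$, where $r_{S^*}\leq r_{R^*}\leq\theta r_T$. Then
\begin{gather*}
\varrho((z,r_{R^*}),p_{R^*})\leq M_1+1,\qquad\varrho((z,r_{S^*}),p_{S^*})\leq M_1+1,\\
\varrho((z,r_T),p_T)\leq C(J_0,M).
\end{gather*}
Consider the geodesic quadrilateral with vertices $(z,r_T)$, $(z,r_{S^*})$, $p_{S^*}$ and $p_T$. The point $(z,r_{R^*})$ lies on its first side, at distance at least $\log(1/\theta)$ from $(z,r_T)$. If $\theta$ is small, this point is at distance more than $2$ from the side joining $p_T$ to $(z,r_T)$. It follows that $p_{R^*}$ is within distance $2M_1+4$ of the geodesic from $p_T$ to $p_{S^*}$.

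By (b) and (a), there is a cube $Q\supset S^*$ with $k(x_Q,x_{R^*})\leq C_1$, where $C_1$ depends neither on $J_0$ nor on $M$. We fix $J_0$, in terms of $C_1$, so large that this inequality forces $Q\subset R$. Then $S^*\subset R$, and hence $S=R$.
\end{proof}

\section{Level sets and radial limits of quasiconformal maps}\label{s:appl}

We now return to the unit ball and apply Theorem \ref{t:transfer} to two different families.

\subsection{Level sets}
\begin{proof}[Proof of Theorem \ref{t:HW}]
A bounded number of balls $B(\omega,3/2)$, $\omega\in\partial B$, cover $B$, so we may assume that $t\leq3/2$. Let $\phi:\U\to B$ be a M\"obius map with $\phi(0)=\omega$ and $\phi(e_n)=0$, and put $f:=g^{-1}\circ\phi$. The set $\phi^{-1}(B\cap B(\omega,t))$ is covered by $2^m$ boxes $\overline{Q_0}\times(0,\ell_{Q_0}]$ with $\ell_{Q_0}\sim t$. On these boxes, $1-|\phi(x)|\sim x_n$.

If $Q\subset Q_0$, then (W1) and the regularity of $\Gamma$ give
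\[
\tau_g\sim\frac{\ell_Q}{r_Q}\ \text{ on }f(W_Q),\qquad\cH^m(\Gamma\cap f(W_Q))\lesssim r_Q^m .
\]
The integral in \eqref{eq:main} is therefore at most a constant multiple of
\[
\sum_{Q_0}\ \sum_{Q\in\cF,\ Q\subset Q_0}|Q| .
\]
By Lemma \ref{l:F} and Theorem \ref{t:transfer}, this is $\lesssim t^m$.
\end{proof}

\subsection{Radial limits}
The idea is to surround a small set by many nested layers that together form a packed family. Nested covers of this type are familiar from the theory of elliptic measure \cite{KKPT}.

\begin{proof}[Proof of Theorem \ref{t:BJ}]
Let $Q_0:=[0,1)^m$. The sphere $\partial B$ is covered by a bounded number of sets $\phi(Q_0)$, where $\phi:\U\to B$ is a M\"obius map with $\phi(e_n)=0$. We fix one such map and write $f$ for $f\circ\phi$. By (W1) and outer regularity, we may assume that $E$ is relatively open in $\Gamma$ and that $\cH^m(E)\lesssim\eta\,r_{Q_0}^m$.

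If the radial limit at $\phi(\xi)$ is $z\in E$, then $z\in\partial D$. By (W1), it follows that $y_Q\to z$ and $r_Q\to0$ as the cubes $Q\ni\xi$ shrink. Let $F$ be the set of such $\xi\in Q_0$. As $\kappa$ is arbitrary, it suffices to show that $|F|\leq2\kappa$ when $\eta$ is small.

By Lemma \ref{l:shadow}, choose $M$ such that $|F_M(Q)|\leq\kappa|Q|$ for all $Q$. Call $Q$ \emph{distant} if $\dist(y_Q,\Gamma)>Mr_Q$. For such a cube, $F\cap Q\subset F_M(Q)$. Summing over the maximal distant subcubes of $Q_0$, we see that they cover a part of $F$ of measure at most $\kappa$. Let $F'$ be the rest of $F$. We may assume that $F'\neq\emptyset$, so that $Q_0$ is not distant.

Write $\mu:=\cH^m|_\Gamma$, and let $\mathcal M$ be the noncentered Hardy--Littlewood maximal operator of $(\Gamma,\mu)$. For $\Lambda>1$ and an integer $q$, both to be chosen, consider the relatively open sets
\[
O_j:=\{z\in\Gamma:\,\mathcal M\chi_E(z)>\Lambda^{-j}\},\qquad j=0,\dots,q .
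\]
They increase with $j$, and $E\subset O_1$. Moreover, $\mu(O_q)\lesssim\Lambda^q\eta\,r_{Q_0}^m$. With $z_Q$ a point of $\Gamma$ closest to $y_Q$, put
\[
h_j(Q):=\frac{\dist(z_Q,\Gamma\setminus O_j)}{r_Q}.
\]
If $\eta$ is small in terms of $\Lambda$ and $q$, then $h_j(Q_0)<1$ for all $j$, by the regularity of $\Gamma$.

Let $\xi\in F'$ and $1\leq j\leq q$. As the cubes $Q\ni\xi$ shrink, $h_j(Q)\to\infty$. For two consecutive such cubes $Q\supset Q'$, we have $h_j(Q')\lesssim_M1+h_j(Q)$ by (W1). Hence there is $H=H(M)$ such that $F'$ is covered by each of the families
\[
\cG_j:=\{Q\subset Q_0:\,Q\text{ is not distant and }1\leq h_j(Q)\leq H\},\qquad j=1,\dots,q .
\]

For $Q\in\cG_j$, the set $\Delta_Q:=\Gamma\cap B(z_Q,r_Q/2)$ is contained in $O_j$. We claim that, if $\Lambda=\Lambda(M)$ is large,
\begin{equation}\label{eq:sparse}
\mu(\Delta_Q\setminus O_{j-1})>\tfrac12\mu(\Delta_Q).
\end{equation}
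There is a point of $\Gamma\setminus O_j$ within distance $Hr_Q$ of $z_Q$. Therefore the average of $\chi_E$ over any ball centered on $\Gamma$, of radius at least $r_Q$ and meeting $\Delta_Q$, is at most $C(H)\Lambda^{-j}$. For $\Lambda\geq C(H)$, only smaller balls can witness membership in $\Delta_Q\cap O_{j-1}$. The weak type $(1,1)$ inequality then gives
\[
\mu(\Delta_Q\cap O_{j-1})\lesssim\Lambda^{j-1}\mu(E\cap B(z_Q,3r_Q))\lesssim_H\Lambda^{-1}r_Q^m,
\]
and \eqref{eq:sparse} follows.

The sets $O_j\setminus O_{j-1}$ are disjoint, so \eqref{eq:sparse} shows that the families $\cG_j$ are disjoint. Furthermore, the sets $\Delta_Q\setminus O_{j-1}$, with $Q\in\cG_j$ and $1\leq j\leq q$, have overlap at most $C(M)$. Indeed, a point $z$ of such a set determines $j$, and it satisfies
\[
r_Q\sim_M\dist(z,\Gamma\setminus O_j),\qquad|y_Q-z|\leq(M+1)r_Q,
\]
so (W3) applies. By \eqref{eq:sparse} and the regularity of $\Gamma$, the family $\cG:=\bigcup_j\cG_j$ is $C(M)$-packed, with a constant independent of $q$. Theorem \ref{t:transfer} yields
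\[
q\,|F'|\leq\sum_{Q\in\cG}|Q|\lesssim_M1 .
\]
We choose $q$ so large that $|F'|\leq\kappa$, and finally $\eta$ as required above.
\end{proof}

\appendix
\section{Good cubes and half-spaces}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:good}]
By (W1), there is $M_2\geq1$, independent of $A$, $J$ and $\ep$, such that $\dist(\cdot,\Gamma)\leq M_2\delta$ on $f(W_{Q'})$ for every near cube $Q'$. Put $y:=f(x)$ and $y':=f(x')$. By \eqref{eq:GO}, the mutual $k_D$-distances of $y$, $y'$ and $y_Q$ are bounded by a number $s=s(A)\geq1$. Let $V$ be the closed $k_D$-ball with center $y_Q$ and radius $10M_2s$. It is a compact connected subset of $D$.

If $J$ is large in terms of $A$, then every cube $Q'$ for which $f(W_{Q'})$ comes within $k_D$-distance $1$ of $V$ is a neighbor of $Q$. Since $Q$ is good, these cubes are near and do not belong to $\cF$. Consequently,
\[
\tfrac12\delta\leq\dist(\cdot,\Gamma)\leq M_2\delta\quad\text{on }V .
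\]
For $u\in V$ we have $\delta(u)\sim_Ar_Q$ and $|u-z_Q|\lesssim_Ar_Q$. Recall that $b\beta(z_Q,r_Q/\ep)\leq\ep^2$. If $\ep$ is small in terms of $A$, there is thus a hyperplane $P$ with
\[
|\dist(u,\Gamma)-\dist(u,P)|\leq2\ep r_Q\leq\tfrac14\delta(u)\quad\text{for all }u\in V .
\]
It follows that
\begin{equation}\label{eq:compare}
\tfrac14\delta\leq\dist(\cdot,P)\leq2M_2\delta\quad\text{on }V .
\end{equation}
In particular, $V$ lies in one of the half-spaces $H$ bounded by $P$.

A $k_D$-geodesic from $y$ to $y'$ stays in $V$, so $k_H(y,y')\leq4s$ by \eqref{eq:compare}. Now follow the $k_H$-geodesic from $y$ to $y'$. As long as it stays in $V$, its $k_D$-length is at most $8M_2s$, again by \eqref{eq:compare}. It therefore remains within $k_D$-distance $9M_2s$ of $y_Q$ and never reaches $\partial V$. Using \eqref{eq:compare} and \eqref{eq:j}, we conclude that
\begin{align*}
k_D(y,y')&\leq2M_2\,k_H(y,y')\leq4M_2\log\Big(1+\frac{4|y-y'|}{\min\{\delta(y),\delta(y')\}}\Big)\\
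&\leq4M_2\big(\log4+\varrho(p(x),p(x'))\big).
\end{align*}
The lemma follows from \eqref{eq:GO} for $f^{-1}$.
\end{proof}

\end{document}
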